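\documentclass[a4paper,12pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Exponential mixing for the weakly damped Benjamin-Ono equation with white noise on the first Fourier mode}
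\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Benjamin-Ono equation on the torus with a zeroth-order damping of any positive strength and a white-in-time noise, which may act on $\cos$ and $\sin$ only. We prove that there is a unique invariant measure in $H^2_{r,0}(\T)$, and that the law of every solution converges to it exponentially fast. We obtain the same result for the Korteweg-de Vries equation. The main step is a stability estimate whose growth rate is the square root of the one given by the energy method. To prove it, we rewrite the forced equation as a system for the Lax operator and the shift operator, in a frame that moves with the Lax pair.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the weakly damped and randomly forced Benjamin-Ono equation on $\T=\R/2\pi\Z$,
\begin{equation}\tag{BO}\label{eq:bo}
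\dd u=\big(\partial_x|D|u-\partial_x(u^2)-\alpha u\big)\dd t+\sum_{j=1}^d h_j\dd W_j .
\end{equation}
Here $D=-i\partial_x$, the damping coefficient $\alpha$ is positive, the $W_j$ are independent real Brownian motions, and the $h_j$ are smooth real functions with zero mean. Our only assumption is
\begin{equation}\label{hyp:noise}
\cos,\ \sin\in\operatorname{span}(h_1,\dots,h_d).
\end{equation}
The basic example is $d=2$, $h_1=\cos$, $h_2=\sin$. We write $\langle f|g\rangle=\frac1{2\pi}\int_0^{2\pi}f\overline g$ and $\widehat f_k=\langle f|e^{ikx}\rangle$. The Sobolev space $H^s_{r,0}$ of real functions with zero mean carries the norm $\|f\|_s^2=\sum_{k\ne0}|k|^{2s}|\widehat f_k|^2$.

We want to know whether the statistics of the solution forget the initial data, and how fast. The damping has no smoothing effect, the nonlinearity loses a derivative, and the noise reaches almost all Fourier modes only through the nonlinearity.

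Our approach comes from Gassot's study~\cite{Gassot} of the deterministic equation damped on $\cos$ and $\sin$. That perturbation is not small and destroys integrability. Nevertheless, Gassot shows that in the spectral variables of the integrable equation, the Birkhoff coordinates of G\'erard and Kappeler~\cite{GK}, it becomes a locally Lipschitz vector field, built from the matrix of the shift operator in an eigenbasis of the Lax operator. She then uses weighted sums of actions as Lyapunov functionals, and removes oscillating terms by integrating by parts in time. We apply the same strategy to~\eqref{eq:bo}. Since white noise produces arbitrarily large solutions, we also have to control how the Lipschitz constants grow.

\subsection{Main results}

For $u_0\in H^2_{r,0}$, equation~\eqref{eq:bo} almost surely has a unique solution in $C(\R_+,H^2_{r,0})$, see Corollary~\ref{cor:gwp}. We denote the Markov semigroup by $\cP_t\varphi(u_0)=\E\varphi(u(t))$. For a function $\varphi$ on $H^s_{r,0}$, we let $|\varphi|_s$ be the sum of its supremum norm and of its Lipschitz constant.

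\begin{thm}[Exponential mixing]\label{thm:bo}
Let $\alpha>0$ and assume~\eqref{hyp:noise}. Then~\eqref{eq:bo} has exactly one invariant probability measure $\mu$ on $H^2_{r,0}$. For every $s\in[-1,2)$ there is $\kappa>0$ such that, for all $R>0$, all $\|u_0\|_2\le R$, all $t\ge0$ and all bounded Lipschitz functions $\varphi$ on $H^s_{r,0}$,
\[
\Big|\cP_t\varphi(u_0)-\int\varphi\dd\mu\Big|\le C_s(R)\,e^{-\kappa t}\,|\varphi|_s .
\]
\end{thm}

The proof also covers the Korteweg-de Vries equation
\begin{equation}\tag{KdV}\label{eq:kdv}
\dd u=\big(-\partial_x^3u-\partial_x(u^2)-\alpha u\big)\dd t+\sum_{j=1}^d h_j\dd W_j .
\end{equation}

\begin{thm}[The Korteweg-de Vries case]\label{thm:kdv}
Theorem~\ref{thm:bo} holds with~\eqref{eq:kdv} in place of~\eqref{eq:bo}.
\end{thm}

For both equations we construct a functional $\ell\ge1$ that is conserved when there is no damping and no noise, and that has exponential moments along solutions. Its size is
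\begin{equation}\label{eq:size}
\ell(u)\asymp1+\|u\|_0^2+\|u\|_2^{2/5}\ \text{ for~\eqref{eq:bo}},\qquad
\ell(u)\asymp1+\|u\|_{L^4}^2+\|u\|_2\ \text{ for~\eqref{eq:kdv}}.
\end{equation}
The two theorems rest on the following estimate, which does not require~\eqref{hyp:noise}.

\begin{thm}[Stability of trajectories]\label{thm:stab}
There are $\varepsilon_0,C_1>0$ such that any two solutions $u,u'$ of~\eqref{eq:bo}, or of~\eqref{eq:kdv}, with the same noise and with initial data in $H^2_{r,0}$ satisfy, for $0<\varepsilon\le\varepsilon_0$ and $T>0$,
\[
\big(\E\|u'(T)-u(T)\|_{-1}^{2\varepsilon}\big)^{1/2}
\le C(T)\,e^{C_1\varepsilon(\ell(u_0)+\ell(u_0'))}\,\|u_0'-u_0\|_{-1}^{\varepsilon}.
\]
\end{thm}

\subsection{Ergodicity for damped and randomly forced equations}

\paragraph{Parabolic equations}
Hairer and Mattingly~\cite{HM06,HM08} proved unique ergodicity and exponential mixing for the two-dimensional Navier-Stokes equations with white noise on a few modes. Kuksin, Nersesyan and Shirikyan~\cite{KNS} treated bounded degenerate noises by controlling the linearized equation. These arguments use parabolic smoothing. So do the constructions of stationary measures for viscous versions of our two equations by Kuksin and Piatnitski~\cite{KP} and by Sy~\cite{Sy}.

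\paragraph{Weakly damped equations with white noise}
Debussche and Odasso~\cite{DO} proved polynomial mixing for the cubic Schr\"odinger equation when sufficiently many modes are forced. The work closest to Theorem~\ref{thm:kdv} is that of Glatt-Holtz, Martinez and Richards~\cite{GMR}, who also build Lyapunov functionals from the integrals of motion. They prove that~\eqref{eq:kdv} has a unique invariant measure when sufficiently many modes are forced, and they obtain an exponential rate when $\alpha$ is large. Theorem~\ref{thm:kdv} removes both restrictions. For~\eqref{eq:bo} we know of no earlier uniqueness or mixing theorem. Zhao~\cite{Zhao} recently proved that the undamped equation is approximately controllable with two Fourier modes, and applied this to a randomly forced equation.

\paragraph{Weakly damped equations with bounded noise}
Exponential mixing for wave and Schr\"odinger equations with bounded noise is proven in~\cite{LWXZZ,CXZZ}. From this line of work we take the principle that a contraction up to a compact part can replace smoothing. With a bounded noise the solutions remain in a bounded set, so the difficulty addressed by Theorem~\ref{thm:stab} does not arise.

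\paragraph{Perturbations of integrable equations}
After~\cite{Gassot}, Birkhoff coordinates were used for Hamiltonian perturbations of the Benjamin-Ono equation~\cite{BG,GL}, for splitting schemes~\cite{ABCM}, and for the attractor of the deterministic weakly damped Korteweg-de Vries equation~\cite{Shan}. The commutation identity~\eqref{eq:shift} below is the one behind G\'erard's explicit formula~\cite{Gerard}. That formula yields error bounds growing linearly in time for the unperturbed equation~\cite{ABCD}.

\subsection{Equation in the frame of the Lax pair}

The energy method bounds the growth rate of $w=u'-u$ by $\|\partial_xu\|_{L^\infty}+\|\partial_xu'\|_{L^\infty}$. For~\eqref{eq:bo} this is at most of order $\Lambda^2$, where $\Lambda=\ell(u)+\ell(u')$. We only have exponential moments for $\Lambda$, so this bound gives no moment of $w$ with a linear dependence on $w(0)$.

Let $L_u$ be the Lax operator, $S$ the shift, and $U(t)$ the unitary propagator of the Lax pair (part~\ref{part:lax}). We take $A=U^*L_uU$ and $M=U^*S^*U$ as unknowns, without diagonalizing $A$. In the basic example they satisfy
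\[
\dd A=\alpha U^*T_uU\dd t-\frac{M+M^*}2\dd W_1-\frac{M^*-M}{2i}\dd W_2,\qquad \dot M=i(2A+1)M,
\]
where $T_u$ is the Toeplitz operator with symbol $u$. Apart from the damping, this is a closed quadratic system. We compare two solutions through the Hilbert-Schmidt norms of $A'-A$ and $M'-M$, after a suitable change of the second frame.

\begin{thm}[Structure of the equation for a difference]\label{thm:structure}
Let $u,u'$ be global solutions of~\eqref{eq:bo} with the same noise and smooth initial data, and let $w=u'-u$. Let $\Lambda=\Lambda(t)\ge1$ satisfy
\begin{equation}\label{eq:scale}
\|u\|_s+\|u'\|_s\le C_0\Lambda^{s+1/2},\qquad0\le s\le2 .
\end{equation}
There are continuous adapted processes $K,Z$ with values in the Hilbert-Schmidt operators such that, with $N^2=\|K\|_\HS^2+\Lambda^2\|Z\|_\HS^2$ and $C$ depending only on $C_0$, $\alpha$ and the $h_j$:
\begin{enumerate}
\item $\|w(t)\|_{-1}\le CN(t)$ and $N(0)\le C\Lambda(0)^{3/2}\|w(0)\|_{-1}$;
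\item $\dd K=K_0\dd t+\sum_jK_j\dd W_j$, where $\|K_0\|_\HS\le C\Lambda N$ and $\|K_j\|_\HS\le C\|Z\|_\HS$;
\item $\|Z\|_\HS^2$ is absolutely continuous and $\ddt\|Z\|_\HS^2\le CN\|Z\|_\HS$.
\end{enumerate}
\end{thm}

Thus the drift of $(\|K\|_\HS,\|Z\|_\HS)$ is controlled by the matrix $\left(\begin{smallmatrix}\Lambda&\Lambda^2\\1&\Lambda\end{smallmatrix}\right)$. The coefficient $\Lambda^2$ is still there, but it lies off the diagonal, and the largest eigenvalue is $2\Lambda$. This is exactly the rate that the exponential moments can absorb.

For~\eqref{eq:kdv} the gain comes from the Lyapunov functional instead. The conservation law at the level $H^2$ is coercive, and the damping decreases it, without any correction by a power of the $L^2$ norm. This gives $\|\partial_xu\|_{L^\infty}\le C\ell(u)$.

\subsection{Open questions}

We work in $H^2_{r,0}$, and it would be natural to reach all the spaces in which the deterministic equations are well-posed. Our compactness arguments give no information on the dependence of $\kappa$ on $\alpha$. We also do not know whether a single Brownian motion is enough.

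\subsection{Plan of the paper}

Section~\ref{sec:structure} proves Theorem~\ref{thm:structure}. Section~\ref{sec:flow} constructs the flow and the functional $\ell$, and proves Theorem~\ref{thm:stab}. In section~\ref{sec:linear} we stabilize the linearized equation with a finite-rank control. In section~\ref{sec:mixing} we turn this control into a coupling and prove Theorems~\ref{thm:bo} and~\ref{thm:kdv}. Unless indicated otherwise, the constants $C,c>0$ depend only on $\alpha$ and the $h_j$.

\section{Structure of the equation}\label{sec:structure}

This section concerns~\eqref{eq:bo}, and all functions in it are smooth in $x$. Part~\ref{part:lax} collects algebraic identities. Part~\ref{part:lip} compares operator norms with norms of $w$. Part~\ref{part:diff} derives the system for $K$ and $Z$.

\subsection{The Lax pair and the shift}\label{part:lax}

Let $L^2_+$ be the Hardy space, with basis $e_k=e^{ikx}$, $k\ge0$, and orthogonal projector $\Pi$. Set $H^m_+=\Pi H^m$, $T_bf=\Pi(bf)$ and $S=T_{e^{ix}}$. For $u$ real with zero mean, write $u_+=\Pi u$ and $u_-=\overline{u_+}$, so that
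\begin{equation}\label{eq:toeplitz}
T_u=\sum_{k\ge1}\big(\widehat u_kS^k+\overline{\widehat u_k}S^{*k}\big).
\end{equation}
We define
\[
L_u=D-T_u,\qquad B_u=i\big(T_{|D|u}-T_u^2+L_u^2\big)=i\big(D^2-2T_{u_+}D-2DT_{u_-}\big).
\]
The operator $B_u$ is skew-symmetric, $B_u1=0$ and $L_u1=-u_+$. The Lax pair identity~\cite{GK,Gerard}, which the term $iL_u^2$ does not affect, reads
\begin{equation}\label{eq:lax}
[B_u,L_u]=-T_{\partial_x(|D|u-u^2)} .
\end{equation}
We have $S^*D=(D+1)S^*$ and $[S^*,T_u]f=\langle f|1\rangle S^*u_+$. Also $S^*$ commutes with $T_{u_-}$, and $\langle Df|1\rangle=0$. Hence $[S^*,T_{u_+}D]=T_{u_+}S^*$ and $[S^*,DT_{u_-}]=T_{u_-}S^*$, which gives
\begin{equation}\label{eq:shift}
[S^*,B_u]=i(2L_u+1)S^* .
\end{equation}

\subsection{Lipschitz properties}\label{part:lip}

Let $u,u'$ and $\Lambda\ge1$ satisfy~\eqref{eq:scale}, and let $w=u'-u$. We use the norm
\[
\|w\|_*^2=\sum_{k\ge1}\frac{\min(k,\Lambda)}{k^2}|\widehat w_k|^2,
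\qquad
\tfrac1{\sqrt2}\|w\|_{-1}\le\|w\|_*\le\min\big(\|w\|_0,\Lambda^{1/2}\|w\|_{-1}\big).
\]
Let $\theta=\partial_x^{-1}w$ and $Y=-iT_\theta$. This bounded operator is skew-adjoint, and
\begin{equation}\label{eq:DY}
[D,Y]=-T_w .
\end{equation}

\begin{lem}\label{lem:comm}
If $b$ is a convex combination of $u$ and $u'$, then
\[
\|[Y,S^*]\|_\HS\le\|w\|_{-1},\qquad\|[Y,T_b]\|_\HS\le C\Lambda\|w\|_* .
\]
\end{lem}

\begin{proof}
The first commutator has rank at most one and norm $\|\Pi\theta\|_{L^2}$. For the second, the entry $(j,l)$ of $T_{\theta b}-T_\theta T_b$ is $\sum_{m\ge1}\widehat\theta_{j+m}\widehat b_{-m-l}$, so this operator is a sum of rank one operators. The same holds with $\theta$ and $b$ exchanged. Writing $\theta_m^2=\sum_{k\ge m}|\widehat\theta_k|^2$ and $b_m^2=\sum_{k\ge m}|\widehat b_k|^2$, we get
\[
\|[T_\theta,T_b]\|_\HS\le2\sum_{m\ge1}\theta_mb_m
\le2\Big(\sum_{m\ge1}\frac{\theta_m^2}{(1+m/\Lambda)^2}\Big)^{1/2}\Big(\sum_{m\ge1}(1+m/\Lambda)^2b_m^2\Big)^{1/2}.
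\]
Since $\sum_{m=1}^k(1+m/\Lambda)^{-2}\le\min(k,\Lambda)$, the first sum is at most $\|w\|_*^2$. The second is at most $C(\|b\|_{1/2}^2+\Lambda^{-2}\|b\|_{3/2}^2)\le C\Lambda^2$.
\end{proof}

The next lemma says that $u$ and $u'$ are close whenever the pairs $(L_u,S^*)$ and $(L_{u'},S^*)$ are almost unitarily equivalent.

\begin{lem}\label{lem:recover}
Let $\cU$ be a unitary operator on $L^2_+$ that preserves $H^1_+$. Assume that $K=L_{u'}\cU-\cU L_u$ and $Z=S^*\cU-\cU S^*$ extend to Hilbert-Schmidt operators. Then
\[
\|w\|_*\le C\big(\|K\|_\HS+\Lambda\|Z\|_\HS\big).
\]
\end{lem}

\begin{proof}
If $\|Z\|_\HS\ge\frac12$, it suffices to use $\|w\|_*\le\|w\|_0\le C\Lambda^{1/2}$. Assume now $\|Z\|_\HS<\frac12$. Write $\cU1=a+g$ and $\cU^*1=\overline a+\widetilde g$, where $a=\langle\cU1|1\rangle$ and $g,\widetilde g$ have zero mean. Since $S^*g=Z1$,
\[
\|g\|_{L^2}^2=\|\widetilde g\|_{L^2}^2=1-|a|^2\le\|Z\|_\HS^2 .
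\]
In particular $|a|\ge\frac12$. We take the $k$-th Fourier coefficient, $k\ge1$, of the identity $K1=L_{u'}(a+g)+\cU u_+$. First,
\[
\langle L_{u'}(a+g)|e_k\rangle=k\widehat g_k-a\widehat{u'}_k-\langle u'g|e_k\rangle .
\]
Next, $S^{*k}\cU=\cU S^{*k}+\sum_{j<k}S^{*j}ZS^{*(k-1-j)}$, so that
\[
\langle\cU u_+|e_k\rangle=a\widehat u_k+\langle S^{*k}u_+|\widetilde g\rangle+\sum_{j=0}^{k-1}\langle S^{*(k-1-j)}u_+|Z^*e_j\rangle .
\]
By the Cauchy-Schwarz inequality, the square of the modulus of the last sum is at most
\[
\|Z\|_\HS^2\sum_{j<k}\|S^{*j}u_+\|_{L^2}^2\le\|Z\|_\HS^2\min\big(k\|u\|_0^2,\|u\|_{1/2}^2\big).
\]
The terms $\langle u'g|e_k\rangle$ and $\langle S^{*k}u_+|\widetilde g\rangle$ are bounded by $C\Lambda^{1/2}\|Z\|_\HS$. Therefore
\[
a\widehat w_k=k\widehat g_k-\langle K1|e_k\rangle+r_k,\qquad|r_k|^2\le C\Lambda\min(k,\Lambda)\|Z\|_\HS^2 .
\]
We square, multiply by $\min(k,\Lambda)k^{-2}$ and sum. As $\sum_k\min(k,\Lambda)^2k^{-2}\le C\Lambda$, we find
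\[
\|w\|_*^2\le C\big(\Lambda\|Z\|_\HS^2+\|K\|_\HS^2+\Lambda^2\|Z\|_\HS^2\big).\qedhere
\]
\end{proof}

\subsection{Equation for the difference of two solutions}\label{part:diff}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
$\bullet$ We first define the two frames, and an auxiliary propagator, by
\begin{align*}
\dot U&=B_uU,& U(0)&=\mathrm{Id},\\
\dot U'&=(B_{u'}+\alpha Y)U',& U'(0)&=e^{-Y(0)},\\
\dot U''&=\big(B_{u'}+\alpha Y+i(2L_{u'}+1)\big)U'',& U''(0)&=e^{-Y(0)} .
\end{align*}
Each generator is $iD^2$ plus a skew-symmetric operator of order one, whose coefficients are smooth in $x$ and continuous in $t$. By the usual energy estimates, these operators are unitary, adapted and strongly continuous. They and their inverses are bounded on every $H^m_+$, locally uniformly in time. Set
\[
A=U^*L_uU,\quad M=U^*S^*U,\quad A'=U'^*L_{u'}U',\quad M'=U'^*S^*U',
\]
and $K=A'-A$, $Z=M'-M$.

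By~\eqref{eq:lax}, $\dd L_u=([B_u,L_u]+\alpha T_u)\dd t-\sum_jT_{h_j}\dd W_j$, and likewise for $u'$. By~\eqref{eq:DY},
\[
T_{u'}+[L_{u'},Y]=T_u+[Y,T_{u'}] .
\]
This cancellation is the reason for adding $\alpha Y$ to the second frame: it removes $T_w$, which is not compact. Using also~\eqref{eq:shift}, we obtain, on smooth vectors,
\begin{align*}
\dd A&=\alpha U^*T_uU\dd t-\sum_jU^*T_{h_j}U\dd W_j,\\
\dd A'&=\alpha U'^*\big(T_u+[Y,T_{u'}]\big)U'\dd t-\sum_jU'^*T_{h_j}U'\dd W_j,\\
\dot M&=i(2A+1)M,\qquad\dot M'=i(2A'+1)M'+\alpha U'^*[S^*,Y]U' .
\end{align*}
For a real function $b$ with zero mean, \eqref{eq:toeplitz} gives $U'^*T_bU'-U^*T_bU=\Gamma_b(Z)$, where $\Gamma_b$ is the real-linear map
\[
\Gamma_b(X)=\sum_{k\ge1}\overline{\widehat b_k}\sum_{j=0}^{k-1}M'^jXM^{k-1-j}+\text{adjoint}.
\]
Since $M$ and $M'$ are contractions,
\begin{equation}\label{eq:Gamma}
\|\Gamma_b(X)\|_\HS\le2\sum_{k\ge1}k|\widehat b_k|\,\|X\|_\HS\le C\|b\|_1^{1/2}\|b\|_2^{1/2}\|X\|_\HS .
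\end{equation}
The unitary operator $O=U'^*U''$ solves $\dot O=i(2A'+1)O$ with $O(0)=\mathrm{Id}$. Writing $Z=O\widetilde Z$ and subtracting the equations above, we arrive at
\begin{equation}\label{eq:system}
\begin{aligned}
\dd K&=\alpha\big(\Gamma_u(O\widetilde Z)+U'^*[Y,T_{u'}]U'\big)\dd t-\sum_j\Gamma_{h_j}(O\widetilde Z)\dd W_j,\\
\dd\widetilde Z&=O^*\big(2iKM+\alpha U'^*[S^*,Y]U'\big)\dd t .
\end{aligned}
\end{equation}

$\bullet$ We now check that $K$ and $Z$ are Hilbert-Schmidt. At time $0$, we differentiate $e^{sY}L_{u+sw}e^{-sY}$ and $e^{sY}S^*e^{-sY}$ in $s$ and use~\eqref{eq:DY}. This gives
\[
K(0)=-\int_0^1e^{sY}[Y,T_{u+sw}]e^{-sY}\dd s,\qquad Z(0)=\int_0^1e^{sY}[Y,S^*]e^{-sY}\dd s .
\]
By Lemma~\ref{lem:comm}, $N(0)\le C\Lambda(0)^{3/2}\|w(0)\|_{-1}$.

For positive times, regard~\eqref{eq:system} as a linear equation for $(K,\widetilde Z)$, the operators $U,U',O,Y$ being given. Its data and source terms are Hilbert-Schmidt, and its coefficients are adapted and pathwise locally bounded. By localization and Picard iteration, it has a continuous Hilbert-Schmidt solution.

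The coefficients are also locally bounded on the larger Hilbert space of Hilbert-Schmidt operators from $H^2_+$ to $H^{-2}_+$. Indeed this space is stable under adjoints, the powers $M^k$, $M'^k$ and their adjoints have norm $O(1+k^2)$ on $H^{\pm2}_+$, and $u$ and the $h_j$ are smooth. So the solution is unique in the larger space. The pair $(K,\widetilde Z)$ defined above is a continuous solution in that space, because it is strongly continuous and locally bounded from $H^1_+$ to $L^2_+$. Hence it coincides with the Hilbert-Schmidt solution.

$\bullet$ Finally, we apply Lemma~\ref{lem:recover} with $\cU=U'U^*$. The two operators in that lemma are $U'KU^*$ and $U'ZU^*$, so $\|w\|_*\le CN$. This completes point~1. By~\eqref{eq:Gamma}, \eqref{eq:scale} and Lemma~\ref{lem:comm}, the drift of $K$ has norm at most
\[
C\Lambda^2\|Z\|_\HS+C\Lambda\|w\|_*\le C\Lambda N,
\]
and $\|\Gamma_{h_j}(Z)\|_\HS\le C\|Z\|_\HS$. This is point~2. The derivative of $\widetilde Z$ has norm at most $2\|K\|_\HS+\alpha\|w\|_{-1}\le CN$. Since $\|Z\|_\HS=\|\widetilde Z\|_\HS$, point~3 follows.
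\end{proof}

\section{Flow map}\label{sec:flow}

From now on we treat both equations together. We write the dispersion as $\cD=i\sigma(D)$, with $\sigma(k)=k|k|$ for~\eqref{eq:bo} and $\sigma(k)=k^3$ for~\eqref{eq:kdv}.

\subsection{Local well-posedness}

Let $\Omega_T$ be the space of continuous paths $\omega:[0,T]\to\R^d$ with $\omega(0)=0$, with the supremum norm $|\omega|_\infty$ and the Wiener measure. For $\omega\in\Omega_T$, set $\xi=\sum_j\omega_jh_j$. The equation for $u$ means that $z=u-\xi$ solves
\begin{equation}\label{eq:z}
\partial_tz=\cD z-\partial_x\big((z+\xi)^2\big)-\alpha z+(\cD-\alpha)\xi .
\end{equation}
The classical energy method~\cite{BS,Iorio} applies to~\eqref{eq:z}. For $u_0\in H^2_{r,0}$ there is a unique maximal solution, continuous with values in $H^2_{r,0}$. It continues as long as its $H^2$ norm is bounded, and it is smooth in $x$ if $u_0$ is. We denote it by $u(t)=\Sigma_t(u_0,\omega)$. It satisfies
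\begin{equation}\label{eq:H2}
\ddt\|z\|_2\le C\big(\|\partial_xz\|_{L^\infty}+|\omega(t)|\big)\|z\|_2+C\big(|\omega(t)|+|\omega(t)|^2\big).
\end{equation}

The difference of two solutions solves a linear equation of the form
\begin{equation}\label{eq:lin}
\partial_tv=\cD v-2\partial_x(bv)-\alpha v+f,\qquad b\in\cX:=C([0,T],C^1(\T,\R)).
\end{equation}
By Friedrichs' commutator lemma, this equation is well-posed in $H^{-1}_{r,0}$ and in $H^0_{r,0}$, in both time directions, with uniqueness among bounded solutions. Moreover $y=\partial_x^{-1}v$ satisfies
\begin{equation}\label{eq:energy}
\ddt\|y\|_0^2=2\langle\partial_xb|y^2\rangle-2\alpha\|y\|_0^2+2\langle\partial_x^{-1}f|y\rangle .
\end{equation}

\begin{lem}\label{lem:local}
For $T,R>0$ there are $r,C>0$, depending on $T$ and $R$, with the following property. Assume that $u=\Sigma(u_0,\omega)$ exists on $[0,T]$ and that $\sup_t\|u(t)\|_2$, $|\omega|_\infty$ and $\|u_0'\|_2$ are at most $R$. If
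\[
\Delta:=\|u_0'-u_0\|_{-1}+|\omega'-\omega|_\infty\le r,
\]
then $u'=\Sigma(u_0',\omega')$ exists on $[0,T]$, and
\[
\sup_t\|u'(t)\|_2\le C,\qquad\sup_t\|u'(t)-u(t)\|_{-1}\le C\Delta,\qquad\|u'-u\|_\cX\le C\Delta^{1/12}.
\]
\end{lem}

\begin{proof}
As long as $\|u'(t)-u(t)\|_{C^1}\le1$, inequality~\eqref{eq:H2} bounds $\|u'(t)\|_2$. The function $z'-z$ solves~\eqref{eq:lin} with $b=(u+u')/2$ and a source of size $C|\omega'-\omega|_\infty$ in $H^{-1}$. So~\eqref{eq:energy} gives the second bound. The third follows from $\|w\|_{C^1}\le C\|w\|_{-1}^{1/12}\|w\|_2^{11/12}$. For small $r$ this closes the bootstrap.
\end{proof}

\subsection{Lyapunov functionals}

Set $\gamma=1/5$ for~\eqref{eq:bo} and $\gamma=1/2$ for~\eqref{eq:kdv}.

\begin{prop}\label{prop:F}
There is a continuous polynomial functional $F\ge1$ on $H^2_{r,0}$, weakly lower semicontinuous and conserved by the smooth solutions of $\partial_tu=\cD u-\partial_x(u^2)$, such that:
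\begin{enumerate}
\item $F(u)-1\asymp\|u\|_2^2+\|u\|_0^{10}$ for~\eqref{eq:bo}, and $F(u)-1\asymp\|u\|_2^2+\|u\|_{L^4}^4$ for~\eqref{eq:kdv};
\item $\mathrm dF[u].u\ge c(F(u)-1)$;
\item $|\mathrm dF[u].h_j|\le CF(u)^{1-\gamma/2}$ and $|\mathrm d^2F[u].(h_j,h_j)|\le CF(u)^{1-\gamma}$.
\end{enumerate}
\end{prop}

\begin{proof}
$\bullet$ For~\eqref{eq:bo}, let $f(u)=L_u^2u_+=-L_u^31$. Along the unperturbed flow, \eqref{eq:lax} and $B_u1=0$ give $\partial_tf=B_uf$. So $\|f\|_{L^2}^2$ is conserved; it is a weighted sum of actions, like the functionals of~\cite{Gassot}. We split $f$ into homogeneous parts,
\[
f_1=D^2u_+,\qquad f_2=-(DT_u+T_uD)u_+,\qquad f_3=T_u^2u_+ .
\]
Then $\|f_1\|_{L^2}^2=\frac12\|u\|_2^2$. From $\sum_k|\widehat u_k|\le C\|u\|_0^{3/4}\|u\|_2^{1/4}$ and Young's inequality, for every $\nu>0$,
\[
\|f_2\|_{L^2}+\|f_3\|_{L^2}\le C\|u\|_0^{5/4}\|u\|_2^{3/4}+C\|u\|_0^{5/2}\|u\|_2^{1/2}\le\nu\|u\|_2+C_\nu\|u\|_0^5 .
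\]
Hence $\|f\|_{L^2}^2$ and its derivative in the direction $u$, namely $2\operatorname{Re}\langle f_1+2f_2+3f_3|f\rangle$, are both at least $\frac14\|u\|_2^2-C\|u\|_0^{10}$. Points~1 and~2 follow for $F=1+\|f\|_{L^2}^2+C'\|u\|_0^{10}$ with $C'$ large. For point~3, we use
\begin{gather*}
\|\mathrm df[u].h_j\|_{L^2}\le C\big(1+\|u\|_1+\|u\|_{L^\infty}\|u\|_0\big)\le CF^{3/10},\\
\|\mathrm d^2f[u].(h_j,h_j)\|_{L^2}\le C(1+\|u\|_0)\le CF^{1/10},
\end{gather*}
together with $\|f\|_{L^2}\le F^{1/2}$ and $\|u\|_0\le CF^{1/10}$.

$\bullet$ For~\eqref{eq:kdv}, the function $q=-u/3$ solves $\partial_tq=-q_{xxx}+6qq_x$ in the unperturbed case. This equation conserves $I_2+I_3+I_4$, see~\cite{MGK}, where
\[
I_2=\frac12\int q_{xx}^2,\qquad I_3=5\int qq_x^2,\qquad I_4=\frac52\int q^4 .
\]
We set $F=1+I_2+I_3+I_4$, and claim that
\begin{equation}\label{eq:GN}
|I_3|\le aI_2+bI_4\qquad\text{whenever }a,b>0\text{ and }ab\ge5/6 .
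\end{equation}
To see this, let $q$ evolve by the heat equation. Since $\int q_x^2q_{xx}=0$,
\[
\ddt(aI_2+I_3+bI_4)=-\int\big(aq_{xxx}^2-10qq_xq_{xxx}+30bq^2q_x^2\big)\le0,
\]
because $100\le120ab$. The functional tends to $0$ as $t\to+\infty$, so it is nonnegative at $t=0$. Replacing $q$ by $-q$ completes the proof of~\eqref{eq:GN}.

The choice $a=b=\sqrt{5/6}<1$ gives point~1. The choice $a=13/20$, $b=13/10$ gives point~2:
\[
\mathrm dF[u].u=2I_2+3I_3+4I_4\ge\tfrac1{20}I_2+\tfrac1{10}I_4 .
\]
Point~3 follows from $\|u\|_{L^4}\le CF^{1/4}$, $\|u\|_1\le CF^{3/8}$ and $\|u\|_2\le CF^{1/2}$.

$\bullet$ The functions $f_2,f_3,I_3,I_4$ and $\|u\|_0$ are continuous on bounded sets of $H^2$ for the weak topology. This gives the lower semicontinuity in both cases.
\end{proof}

We define $\ell=F^\gamma$, which satisfies~\eqref{eq:size}. Its sublevel sets are bounded in $H^2_{r,0}$ and compact in $H^s_{r,0}$ for every $s<2$. By interpolation,
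\begin{equation}\label{eq:interp}
\begin{aligned}
&\|u\|_s\le C\ell(u)^{s+1/2}\quad(0\le s\le2)&&\text{for~\eqref{eq:bo}},\\
&\|\partial_xu\|_{L^\infty}\le C\|u\|_1^{1/2}\|u\|_2^{1/2}\le C\ell(u)^{7/8}&&\text{for~\eqref{eq:kdv}}.
\end{aligned}
\end{equation}
For smooth data, It\^o's formula, Proposition~\ref{prop:F} and the concavity of $x\mapsto x^\gamma$ give, on the interval of existence,
\begin{equation}\label{eq:dell}
\dd\ell(u)\le(C-2c\,\ell(u))\dd t+\dd m,\qquad\dd\langle m\rangle\le C\ell(u)\dd t,
\end{equation}
where $m$ is a continuous local martingale.

\begin{cor}[Global well-posedness]\label{cor:gwp}
For $u_0\in H^2_{r,0}$ the solution is almost surely global. There is $\eta_0>0$ such that, for $0<\eta\le\eta_0$ and $T,R>0$,
\begin{gather}
\E\,e^{\eta\ell(u(T))}\le C\exp\big(\eta e^{-cT}\ell(u_0)\big),\label{eq:M1}\\
\E\exp\Big(\eta c\int_0^T\ell(u)\dd t\Big)\le e^{\eta\ell(u_0)+CT},\label{eq:M2}\\
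\PP\Big(\sup_{t\le T}\ell(u(t))>R\Big)\le e^{\eta_0(\ell(u_0)-R)+CT}.\label{eq:M3}
\end{gather}
Moreover, the solution without noise is global, and $\|\Sigma_t(u_0,0)\|_2\le C(R)e^{-ct}$ if $\ell(u_0)\le R$.
\end{cor}

\begin{proof}
Let $u_0$ be smooth, and set $\eta(t)=\eta e^{-c(T-t)}$. By~\eqref{eq:dell}, if $\eta_0$ is small, the processes
\[
\exp\Big(\eta\ell(u(t))+\eta c\int_0^t\ell(u)-C\eta t\Big),\qquad\exp\Big(\eta(t)\ell(u(t))-C\int_0^t\eta(s)\dd s\Big)
\]
are positive local supermartingales. The maximal inequality for the first one gives~\eqref{eq:M3} up to the time of existence, so the solution is global. Taking expectations gives~\eqref{eq:M2} and~\eqref{eq:M1}. Without noise, $\ddt F\le-\alpha c(F-1)$.

For general $u_0$, choose smooth data converging to $u_0$ in $H^2$. By~\eqref{eq:M3} and Fatou's lemma, almost surely a subsequence of the corresponding solutions is bounded in $H^2$ on $[0,T]$. Lemma~\ref{lem:local} then shows that $u$ exists on $[0,T]$, and that the whole sequence converges to $u$ in $C([0,T],H^{-1})$. The estimates pass to the limit by lower semicontinuity. The case without noise is treated in the same way.
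\end{proof}

\subsection{Stability of trajectories}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
By the approximation just used and Fatou's lemma, we may assume that the data are smooth. Let $\Lambda=\ell(u)+\ell(u')$ and $w=u'-u$. We claim that
\begin{equation}\label{eq:pathwise}
\|w(T)\|_{-1}\le C\Lambda(0)^{3/2}\|w(0)\|_{-1}\exp\Big(C\int_0^T\Lambda\dd t+\tfrac12n(T)\Big),
\end{equation}
where $n$ is a continuous martingale with $n(0)=0$ and $\dd\langle n\rangle\le C\dd t$. For~\eqref{eq:kdv} this holds with $n=0$, by~\eqref{eq:energy} and~\eqref{eq:interp}.

For~\eqref{eq:bo}, condition~\eqref{eq:scale} follows from~\eqref{eq:interp}, so Theorem~\ref{thm:structure} applies. By its point~2, the drift of $\|K\|_\HS^2$ is at most $C\Lambda N^2$, and its quadratic variation has density at most $CN^4$. By~\eqref{eq:dell}, the drift of $\Lambda^2$ is at most $C\Lambda$, and its quadratic variation has density at most $C\Lambda^3$. By point~3, $\Lambda^2\ddt\|Z\|_\HS^2\le C\Lambda N^2$. Since $\Lambda^3\|Z\|_\HS^4\le N^4$, adding up gives
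\[
\dd N^2\le C\Lambda N^2\dd t+N^2\dd n,\qquad\dd\langle n\rangle\le C\dd t .
\]
By It\^o's formula, $N^2\exp(-n-C\int_0^t\Lambda)$ is nonincreasing. Together with point~1, this proves~\eqref{eq:pathwise}.

We raise~\eqref{eq:pathwise} to the power $2\varepsilon$, and apply H\"older's inequality to the three factors involving $\int\ell(u)$, $\int\ell(u')$ and $n$. For small $\varepsilon$, inequality~\eqref{eq:M2} applies with $\eta=C\varepsilon$, while $\E e^{3\varepsilon n(T)}\le e^{CT}$. Since $\Lambda(0)\le e^{\Lambda(0)}$, the theorem follows, with $C_1$ independent of $T$.
\end{proof}

\section{The linearized equation}\label{sec:linear}

Fix $T>0$. For $b\in\cX$ and a control $g\in C([0,T],\R^d)$, we write the solution of~\eqref{eq:lin} with $f=\sum_jg_jh_j$ as
\[
v(T)=J_bv(0)+I_bg\in H^{-1}_{r,0}.
\]
For fixed $v(0)$ and $g$, this depends continuously on $b\in\cX$. Indeed, for $v(0)\in H^0_{r,0}$ this follows from~\eqref{eq:energy} applied to a difference, and the general case follows by density. We show that high frequencies decay at the rate $\alpha$ (part~\ref{part:high}), and that low frequencies can be cancelled by a control (part~\ref{part:low}).

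\subsection{High frequencies}\label{part:high}

Products of two different Fourier modes oscillate in time, and we remove them by an integration by parts as in~\cite{Gassot}. In control theory this type of statement is known as propagation of compactness, see~\cite{LLR}.

\begin{lem}\label{lem:high}
Let $b_n\to a$ in $\cX$, and let $v_n\rightharpoonup0$ in $H^{-1}_{r,0}$ with $\|v_n\|_{-1}\le1$. Then
\[
\limsup_n\|J_{b_n}v_n\|_{-1}\le e^{-\alpha T}.
\]
\end{lem}

\begin{proof}
Let $y_n$ be the primitive with zero mean of the solution with coefficient $b_n$, data $v_n$ and no source. It is bounded in $C([0,T],L^2)$, and $\partial_ty_n$ is bounded in $H^{-3}$. By Ascoli's theorem and uniqueness for~\eqref{eq:lin}, $y_n\to0$ in $C([0,T],H^{-1})$. By~\eqref{eq:energy},
\[
e^{2\alpha T}\|y_n(T)\|_0^2=\|y_n(0)\|_0^2+2\int_0^Te^{2\alpha t}\langle\partial_xb_n|y_n^2\rangle\dd t .
\]
The function $e^{2\alpha t}\partial_xb_n$ converges uniformly to a continuous function with zero mean in $x$. So it suffices to prove that, for $k\ne0$ and $\chi\in C^1([0,T])$,
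\begin{equation}\label{eq:osc}
\int_0^T\chi(t)\langle e^{ikx}y_n|y_n\rangle\dd t\longrightarrow0 .
\end{equation}

As $\sigma$ is strictly increasing, we may define $G=e^{ikx}\big(\sigma(D+k)-\sigma(D)\big)^{-1}$. This operator has order at most $-1$, and $[\cD,G]=ie^{ikx}$. Up to operators of order $-1$, both $G\partial_x$ and $\partial_xG$ equal $c_ke^{ikx}\sgn(D)$, where $c_k=i/(2k)$ for~\eqref{eq:bo} and $c_k=0$ for~\eqref{eq:kdv}.

Dropping the index $n$, the equation reads
\[
\partial_ty=\cD y-2\partial_x(by)+e,\qquad e=2y\partial_xb-2\langle y\partial_xb|1\rangle-\alpha y,
\]
where $\|e\|_0\le C\|y\|_0$. The transport term contributes $-2\langle G\partial_x(by)-b\partial_xGy|y\rangle$ to the derivative of $\langle Gy|y\rangle$. Therefore
\[
\ddt\langle Gy|y\rangle=-i\langle e^{ikx}y|y\rangle-2c_k\big\langle e^{ikx}[\sgn(D),b]y\big|y\big\rangle+O\big(\|y\|_0\|y\|_{-1}\big).
\]
This is justified first for $y\in H^1$, then by density. We multiply by $\chi$ and integrate by parts in time. The terms containing $\langle Gy_n|y_n\rangle$, and the remainder, tend to zero. The commutator $[\sgn(D),a(t)]$ is compact, because $a(t)$ is a uniform limit of trigonometric polynomials. Since $y_n(t)\rightharpoonup0$ and $b_n\to a$ uniformly, the commutator term tends to zero by dominated convergence. This proves~\eqref{eq:osc}.
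\end{proof}

\subsection{Low frequencies}\label{part:low}

Let $\Omega_T^*$ be the set of paths such that, for every rational $t\in[0,T)$, the sequence $\sqrt n\,(\omega(t+1/n)-\omega(t))$ is dense in $\R^d$. This Borel set has full Wiener measure. Indeed, a given ball is visited infinitely often with positive probability, hence with probability one by Blumenthal's law. The following argument, which separates the Brownian part of $u$ from the rest, goes back to Mattingly and Pardoux~\cite{MP}.

\begin{lem}\label{lem:dense}
Assume~\eqref{hyp:noise}. If $\omega\in\Omega_T^*$ and $u=\Sigma(u_0,\omega)$ exists on $[0,T]$, then $I_u$ has dense range in $H^{-1}_{r,0}$.
\end{lem}

\begin{proof}
Let $\psi_T\in H^1_{r,0}$ annihilate the range. Let $p\in C([0,T],H^0_{r,0})$ solve
\[
\partial_tp=\cD p-2\partial_x(up)+\alpha p,\qquad p(T)=\partial_x\psi_T .
\]
Then $\psi=\partial_x^{-1}p$ solves the adjoint of~\eqref{eq:lin}, so that
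\[
0=\langle I_ug|\psi_T\rangle=\sum_j\int_0^Tg_j(t)\langle h_j|\psi(t)\rangle\dd t
\]
for all $g$. By~\eqref{hyp:noise}, $\widehat p_1\equiv0$ on $[0,T]$. We show that $\widehat p_k\equiv0$ implies $\widehat p_{k+1}\equiv0$ for $k\ge1$. Since $p$ is real with zero mean, this gives $\psi_T=0$.

If $\widehat p_k\equiv0$, the equation gives $\widehat{(up)}_k\equiv0$, that is,
\begin{equation}\label{eq:relation}
\widehat{(zp)}_k(t)+\sum_j\omega_j(t)\,\widehat{(h_jp)}_k(t)=0 .
\end{equation}
The functions $\widehat{(h_jp)}_k$ are Lipschitz in time, since $\partial_tp$ is bounded in $H^{-3}$. So is $\widehat{(zp)}_k$. To see this, differentiate the partial sums $\sum_{|l|\le n}\widehat z_{k-l}\widehat p_l$. The dispersion produces the factor $\sigma(k-l)+\sigma(l)=O(1+l^2)$, for fixed $k$, and the resulting sum is bounded by $C\|z\|_2\|p\|_0$. The nonlinear terms are bounded by $C(\|u^2\|_{H^1}\|p\|_0+\|z\|_1\|up\|_{L^2})$, and the others are clearly bounded. All these bounds are uniform in $n$.

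Subtracting~\eqref{eq:relation} at two times $s$ and $t$, we get
\[
\sum_j\big(\omega_j(s)-\omega_j(t)\big)\widehat{(h_jp)}_k(t)=O(|s-t|).
\]
We take $t$ rational and $s=t+1/n$, and multiply by $\sqrt n$. The definition of $\Omega_T^*$ shows that $\widehat{(h_jp)}_k(t)=0$ for every $j$. By continuity this holds for all $t$. By~\eqref{hyp:noise}, $\widehat p_{k+1}=\widehat{(e^{-ix}p)}_k\equiv0$.
\end{proof}

\begin{prop}[Stabilization]\label{prop:control}
Under the assumptions of Lemma~\ref{lem:dense}, there are a bounded linear map $\Psi:H^{-1}_{r,0}\to C([0,T],\R^d)$ and a neighborhood of $u$ in $\cX$ such that, for all $b$ in this neighborhood and all $v\in H^{-1}_{r,0}$,
\[
\|J_bv+I_b\Psi v\|_{-1}\le3e^{-\alpha T}\|v\|_{-1}.
\]
\end{prop}

\begin{proof}
Let $\pi_n$ be the projector on the frequencies $|k|\le n$. There is $n$ such that $\|J_b(1-\pi_n)\|\le2e^{-\alpha T}$ whenever $\|b-u\|_\cX\le1/n$, for otherwise we would obtain sequences contradicting Lemma~\ref{lem:high}. Applying Lemma~\ref{lem:dense} to a basis of the range of $\pi_n$, we find $\Psi=\Psi\pi_n$ with $\|(J_u+I_u\Psi)\pi_n\|<e^{-\alpha T}$. Since $\pi_n$ has finite rank, this strict inequality persists for $b$ close to $u$.
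\end{proof}

\section{Long time asymptotics}\label{sec:mixing}

We now assume~\eqref{hyp:noise}. We build a coupling for close data (part~\ref{part:close}) and for bounded data (part~\ref{part:far}). We conclude with the weak Harris argument of Hairer, Mattingly and Scheutzow~\cite{HMS}, which we recall in part~\ref{part:end}.

Write $\Lambda(u,u')=\ell(u)+\ell(u')$ and fix $\eta=\eta_0/8$. By~\eqref{eq:M1} and the Cauchy-Schwarz inequality, every coupling $(X,X')$ of the laws of $u(T)$ and $u'(T)$ satisfies
\begin{equation}\label{eq:weight}
\big(\E e^{4\eta\Lambda(X,X')}\big)^{1/4}\le C_2\exp\big(\eta e^{-cT}\Lambda(u_0,u_0')\big),
\end{equation}
with $C_2$ independent of $T$. We fix $0<\varepsilon\le\min(\varepsilon_0,1)$ with $C_1\varepsilon\le\eta/4$, and then $T$ such that
\begin{equation}\label{eq:T}
e^{-cT}\le\tfrac12,\qquad C_2\big(3e^{-\alpha T}\big)^\varepsilon\le\tfrac18 .
\end{equation}
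For $\delta\in(0,1]$, we define the continuous cost
\[
\rho(u,u')=\min\Big(1,\ \delta^{-1}\|u'-u\|_{-1}^\varepsilon\,e^{\eta\Lambda(u,u')}\Big)
\]
on $H^2_{r,0}\times H^2_{r,0}$. We let $\cW_\rho(\nu,\nu')$ be the infimum of $\E\rho(X,X')$ over the couplings of two probability measures $\nu,\nu'$. The law of $u(t)$ is denoted by $\cP_t(u_0,\cdot)$.

\subsection{Coupling of close initial data}\label{part:close}

\begin{prop}\label{prop:close}
If $\delta$ is small enough, then $\rho(u_0,u_0')<1$ implies
\[
\cW_\rho\big(\cP_T(u_0,\cdot),\cP_T(u_0',\cdot)\big)\le\tfrac12\rho(u_0,u_0').
\]
\end{prop}

\begin{proof}
Write $w_0=u_0'-u_0$, $\Lambda_0=\Lambda(u_0,u_0')$ and $\rho_0=\delta^{-1}\|w_0\|_{-1}^\varepsilon e^{\eta\Lambda_0}<1$.

$\bullet$ We first treat large data, using the same noise for both solutions. By Theorem~\ref{thm:stab} and~\eqref{eq:weight},
\[
\E\rho(u(T),u'(T))\le C(T)C_2\,e^{-\eta\Lambda_0/4}\rho_0 .
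\]
This is at most $\rho_0/2$ when $\Lambda_0\ge R$, for some $R$ independent of $\delta$. From now on, $\Lambda_0\le R$.

$\bullet$ We next select finitely many controls. Choose $\tau>0$ with $C(T)C_2\tau^{1/4}\le\frac18$, and a compact set $\mathcal K\subset\Omega_T^*$ of Wiener measure at least $1-\tau/2$. For $R'>0$, set
\[
\mathcal C=\Big\{(v_0,\omega):\ \ell(v_0)\le R,\ \omega\in\mathcal K,\ \sup_{t\le T}\|\Sigma_t(v_0,\omega)\|_2\le R'\Big\}.
\]
By~\eqref{eq:M3}, we can fix $R'$ so that $\PP((v_0,W)\notin\mathcal C)\le\tau$ whenever $\ell(v_0)\le R$. By Lemma~\ref{lem:local} and lower semicontinuity, $\mathcal C$ is closed in $H^{-1}_{r,0}\times\Omega_T$. Hence it is compact.

Let $\Psi$ be the map given by Proposition~\ref{prop:control} at a point of $\mathcal C$. Assume that $(u_0,\omega)$ is close to this point and that $\|w_0\|_{-1}$ is small, and set $\omega'=\omega+\int_0^\cdot\Psi w_0$. By Lemma~\ref{lem:local}, the solutions $u=\Sigma(u_0,\omega)$ and $u'=\Sigma(u_0',\omega')$ exist on $[0,T]$, and they are close in $\cX$ to the solution associated with this point. Their difference solves~\eqref{eq:lin} exactly, with $b=(u+u')/2$ and the control $\Psi w_0$. Thus
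\begin{equation}\label{eq:good}
\|\Sigma_T(u_0',\omega')-\Sigma_T(u_0,\omega)\|_{-1}\le3e^{-\alpha T}\|w_0\|_{-1}.
\end{equation}
By compactness, $\mathcal C$ is covered by finitely many open balls $\mathcal B_1,\dots,\mathcal B_n$ of $H^{-1}_{r,0}\times\Omega_T$, with maps $\Psi_1,\dots,\Psi_n$, such that for some $r>0$, inequality~\eqref{eq:good} holds with $\Psi=\Psi_i$ whenever $(u_0,\omega)\in\mathcal B_i$, $\Lambda_0\le R$ and $\|w_0\|_{-1}\le r$. We choose Lipschitz functions $\chi_i\ge0$, vanishing outside $\mathcal B_i$, with $\sum_{i\ge1}\chi_i\le1$ everywhere and equality on $\mathcal C$. We set $\chi_0=1-\sum_{i\ge1}\chi_i$ and $\Psi_0=0$. None of these objects depends on $\delta$. We require $\delta\le r^\varepsilon$, so that $\|w_0\|_{-1}\le r$.

$\bullet$ We now construct the coupling. Let $\omega$ be a Brownian path. Draw an index $\mathbf i\in\{0,\dots,n\}$ with conditional probabilities $\chi_i(u_0,\omega)$, and set
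\[
\omega'=\omega+\zeta_{\mathbf i},\qquad\zeta_i=\int_0^\cdot\Psi_iw_0 .
\]
By the Cameron-Martin theorem, the law of $\omega'$ has density $\sum_i\chi_i(u_0,\cdot-\zeta_i)\mathcal E_i$ with respect to the Wiener measure, where $\mathcal E_i$ is the density of the translation by $\zeta_i$. Pinsker's inequality gives $\E|\mathcal E_i-1|\le\|\Psi_iw_0\|_{L^2(0,T)}$. Since $\sum_{i\ge0}\chi_i=1$, the total variation distance from the law of $\omega'$ to the Wiener measure is at most
\[
\sum_{i=1}^n\big(\operatorname{Lip}(\chi_i)|\zeta_i|_\infty+\|\Psi_iw_0\|_{L^2(0,T)}\big)\le C_3\|w_0\|_{-1},
\]
with $C_3$ independent of $\delta$. On an extension of the probability space there is therefore a Brownian path $\omega''$ with
\[
\PP(\omega''\ne\omega')\le C_3\|w_0\|_{-1}\le C_3\delta\rho_0 .
\]
The pair $X=\Sigma_T(u_0,\omega)$, $X'=\Sigma_T(u_0',\omega'')$ is a coupling of the two laws. We split $\E\rho(X,X')$ into three parts.
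\begin{enumerate}
\item The event $\{\omega''\ne\omega'\}$ contributes at most $C_3\delta\rho_0$, since $\rho\le1$.
\item On $\{\omega''=\omega',\ \mathbf i\ge1\}$, inequality~\eqref{eq:good} holds. By~\eqref{eq:weight} and~\eqref{eq:T}, this event contributes at most $\rho_0/8$.
\item On $\{\omega''=\omega',\ \mathbf i=0\}$, we have $X'=\Sigma_T(u_0',\omega)$. This event has probability at most $\tau$. By H\"older's inequality with exponents $4,2,4$, Theorem~\ref{thm:stab} and~\eqref{eq:weight}, it contributes at most $\tau^{1/4}C(T)C_2\rho_0\le\rho_0/8$.
\end{enumerate}
It remains to require $C_3\delta\le\frac14$.
\end{proof}

We fix such a $\delta$. For a continuous nonnegative cost on a Polish space, optimal couplings can be chosen measurably in the marginals~\cite[Corollary~5.22]{Villani}. Since $\rho\le1$, Proposition~\ref{prop:close} shows that $\cP_T$ does not increase $\cW_\rho$. Hence the conclusion of the proposition also holds for $\cP_{nT}$, for every $n\ge1$.

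\subsection{Coupling of bounded initial data}\label{part:far}

\begin{lem}\label{lem:far}
For every $R>0$ there are $n\ge1$ and $p_0>0$ such that $\Lambda(u_0,u_0')\le R$ implies
\[
\cW_\rho\big(\cP_{nT}(u_0,\cdot),\cP_{nT}(u_0',\cdot)\big)\le1-p_0 .
\]
\end{lem}

\begin{proof}
Without noise, both solutions are bounded by $C(R)e^{-ct}$ in $H^2$. By Lemma~\ref{lem:local} on $[0,nT]$, there is $r_n>0$, depending only on $n$ and $R$, such that $|\omega|_\infty\le r_n$ implies
\[
\|u(nT)\|_{-1}\le2C(R)e^{-cnT},\qquad\int_0^{nT}\big(\|\partial_xz\|_{L^\infty}+|\omega|+|\omega|^2\big)\dd t\le C'(R),
\]
and the same for $u'$ with the same path. By~\eqref{eq:H2}, $\Lambda(u(nT),u'(nT))$ is then bounded independently of $n$. So for $n$ large, $\rho(u(nT),u'(nT))\le\frac12$ on the event $\{|\omega|_\infty\le r_n\}$. This event has positive probability, which we call $2p_0$.
\end{proof}

\subsection{Convergence to the invariant measure}\label{part:end}

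\begin{proof}[Proof of Theorems~\ref{thm:bo} and~\ref{thm:kdv}]
$\bullet$ Let $V=e^{\eta\ell}$ and $\mathcal V(u,u')=V(u)+V(u')$. By~\eqref{eq:M1}, we have $\cP_tV\le CV$ for all $t\geq 0$, and $\cP_tV\le CV^{1/2}$ for $t\ge T$. So there is $C_4$ such that every coupling at a time $t\ge T$ satisfies
\[
\E\mathcal V(X,X')\le\tfrac14\mathcal V(u_0,u_0')+C_4 .
\]
Take $n$ and $p_0$ from Lemma~\ref{lem:far}, with $R$ so large that $\mathcal V\le4C_4$ implies $\Lambda\le R$. Choose $\beta>0$ with $\beta C_4\le\frac12$ and $(1-p_0)(1+2\beta C_4)<1$, and set $\widetilde\rho=(\rho\,(1+\beta\mathcal V))^{1/2}$. For an optimal coupling for $\rho$ at time $nT$, the Cauchy-Schwarz inequality gives
\[
\big(\E\widetilde\rho(X,X')\big)^2\le\E\rho(X,X')\,\Big(1+\tfrac\beta4\mathcal V(u_0,u_0')+\beta C_4\Big).
\]
The ratio of the right-hand side to $\widetilde\rho(u_0,u_0')^2$ is at most
\begin{itemize}
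\item $3/4$, if $\rho(u_0,u_0')<1$;
\item $(1+2\beta C_4)/(1+4\beta C_4)$, if $\rho(u_0,u_0')=1$ and $\mathcal V(u_0,u_0')\ge4C_4$;
\item $(1-p_0)(1+2\beta C_4)$, if $\rho(u_0,u_0')=1$ and $\mathcal V(u_0,u_0')\le4C_4$.
\end{itemize}
Thus $\cP_{nT}$ contracts $\cW_{\widetilde\rho}$ by a factor $q<1$. For $t,t'\ge mnT$, we apply this $m$ times to the laws at times $t-mnT$ and $t'-mnT$. Since $\rho\le\widetilde\rho$ and $\cP_tV\le CV$, we get
\[
\cW_\rho\big(\cP_t(u_0,\cdot),\cP_{t'}(u_0',\cdot)\big)\le Cq^m\,\mathcal V(u_0,u_0')^{1/2}.
\]

$\bullet$ Let $s\in[-1,2)$ and $\vartheta=(2-s)/3$. We have $\|w\|_s\le\|w\|_{-1}^\vartheta\|w\|_2^{1-\vartheta}$, and $\|u'-u\|_2$ is bounded by a power of $\Lambda(u,u')$. Therefore
\[
\min(1,\|u'-u\|_s)\le\min(1,\|u'-u\|_s^\varepsilon)\le C_s\,\rho(u,u')^\vartheta .
\]
By Jensen's inequality, there is $\kappa>0$ such that, for $t'\ge t$,
\begin{equation}\label{eq:cauchy}
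|\cP_t\varphi(u_0)-\cP_{t'}\varphi(u_0')|\le C_s\,e^{-\kappa t}\,\mathcal V(u_0,u_0')^{1/2}\,|\varphi|_s .
\end{equation}

$\bullet$ The measures $\cP_t(0,\cdot)$ have bounded $V$-moments, and the sublevel sets of $V$ are compact in every $H^s_{r,0}$ with $s<2$. By~\eqref{eq:cauchy}, these measures converge weakly in each such space to a probability measure $\mu$. By lower semicontinuity $\int V\dd\mu<\infty$, so $\mu$ is carried by $H^2_{r,0}$. Letting $t'\to+\infty$ in~\eqref{eq:cauchy} with $u_0'=0$ gives the announced estimate.

Let $\varphi$ be bounded and Lipschitz on $H^{-1}_{r,0}$. By Theorem~\ref{thm:stab}, the bounded function $\cP_t\varphi$ is continuous for the $H^{-1}$ topology on each sublevel set of $V$. These sets carry the measures $\cP_{t'}(0,\cdot)$ up to a uniformly small error. Hence
\[
\int\cP_t\varphi\dd\mu=\lim_{t'\to+\infty}\cP_{t'+t}\varphi(0)=\int\varphi\dd\mu .
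\]
Such functions determine the Borel measures on $H^2_{r,0}$, so $\mu$ is invariant. Finally, if $\mu'$ is any invariant probability measure on $H^2_{r,0}$, then $\int\varphi\dd\mu'=\int\cP_t\varphi\dd\mu'\to\int\varphi\dd\mu$ by dominated convergence. Therefore $\mu'=\mu$.
\end{proof}

\end{document}
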